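\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\bt}{\bar\theta}

\begin{document}

\title{H\"ormander's Theorem and Occupation Estimates\\ for General It\^o Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an $\R^d$-valued It\^o process whose coefficients are again It\^o processes down to some finite depth, where they are merely adapted and locally bounded. Lie brackets up to that depth can then be defined along the path. We show that if these brackets span $\R^d$, the process has a density at almost every time. No Markov property, Malliavin differentiability, or continuity of the last coefficients is assumed. Under a uniform form of the bracket condition, we bound the occupation density in $L\log L$. For iterated time integrals of It\^o processes, which include Kolmogorov chains of any length, we obtain Krylov's $L^p$-estimate.

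\medskip\noindent
\textbf{Mathematics Subject Classification (2020):} 60H10, 60H07, 35H10
\end{abstract}

\section{Introduction}

This paper concerns It\^o processes
\begin{equation}\label{eq:ito}
 dX_t=b_t\,dt+\sigma_t\,dW_t
\end{equation}
in $\R^d$, where $W$ is an $m$-dimensional Brownian motion. The coefficients are adapted, but they need not be functions of $X$ or differentiable functionals of $W$. We ask when the law of $X_t$ is absolutely continuous although $\sigma\sigma^T$ is degenerate.

There are two classical sources of densities. If $\sigma\sigma^T$ is invertible, Krylov's estimate \cite[Chapter~2]{Kr} shows that $X_t$ has a density for almost every $t$, with no regularity of the coefficients at all. Fabes and Kenig \cite{FK} showed that exceptional times do occur. If instead $X$ solves an equation with smooth vector fields, the theorem of H\"ormander \cite{Ho}, proved probabilistically by Malliavin \cite{Ma}, replaces invertibility by a condition on Lie brackets.

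Several results lie between these two. Ohashi, Russo and Shamarova \cite{ORS} extend H\"ormander's theorem to path-dependent equations with smooth coefficients. Fournier and Printems \cite{FP} avoid the Malliavin calculus by freezing the coefficients shortly before the terminal time. Their method has been developed in \cite{DR,BC,Ro}, and it requires a modulus of continuity for the coefficient being frozen.

Less is known when the covariance is both degenerate and rough. Brunick \cite{Br} proved uniqueness in law for Kolmogorov chains with continuous covariance, and his Remark~5.5 identifies the absence of a degenerate Krylov estimate as the main obstacle to treating discontinuous covariances. Menozzi \cite{Me} posed the same problem for chains with nonlinear drift. The estimate has recently been obtained in the kinetic case, where $X$ consists of a nondegenerate It\^o process and its own time integral. See Hao and Zhang \cite{HZ} and Loher et al.\ \cite{LMM}; the latter attribute their proof to the AI system Astra. Both proofs work with the Fokker--Planck equation of $X$, which in that case has a fixed hypoelliptic structure. For the general process \eqref{eq:ito}, the Fokker--Planck equation has measurable drift and a covariance with measurable range, and it carries no brackets.

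We show that the two classical theorems nevertheless have a common extension. Write $dY=D_0Y\,dt+\sum_jD_jY\circ dW^j$, and give $D_0$ weight two and each other $D_j$ weight one. In its simplest form, our result is the following.
\begin{quote}
\emph{Suppose that the iterated derivatives $D_{\alpha_1}\cdots D_{\alpha_k}X$ of weight at most $n$ exist, those of weight $n$ being merely adapted and locally bounded. If the vectors
\[
 D_jX,\quad [D_k,D_j]X,\quad [D_l,[D_k,D_j]]X,\ \dots\qquad(j\ne0)
\]
of weight at most $n$ span $\R^d$, then $X_t$ has a density for almost every $t$.}
\end{quote}
Thus $X$ needs only the regularity required to write the brackets down. The case $n=1$ is the qualitative form of Krylov's theorem. For an equation with smooth vector fields, the hypothesis is H\"ormander's parabolic condition.

The precise statements, which allow different components to have different depths, are in Section~\ref{sec:5}. Two examples will indicate their scope. First let $Y'$ and $Y''$ be any two It\^o processes with locally bounded coefficients, and set
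\begin{equation}\label{eq:ex1}
 X_t=\Bigl(Y'_t,\ \int_0^tY''_s\,ds\Bigr).
\end{equation}
One may think of a price and its integrated variance. If $Y'$ and $Y''$ each have invertible covariance, Theorem~\ref{thm:main} gives a density at almost every time. Under uniform bounds, Theorem~\ref{thm:Lp} gives Krylov's estimate. The pair $(Y',Y'')$ may be degenerate, and no relation between its members is assumed. The kinetic case is $Y'=Y''$.

Next let $H^1$ and $H^2$ be It\^o processes with locally bounded coefficients, let $b$ be progressive and locally bounded, and set
\begin{equation}\label{eq:ex2}
 X_t=\Bigl(W^1_t,\ W^2_t,\ \int_0^t\bigl(H^1dW^1+H^2dW^2+b\,ds\bigr)\Bigr).
\end{equation}
Theorem~\ref{thm:main} gives a density at almost every time provided that $d\langle H^1,W^2\rangle/dt\ne d\langle H^2,W^1\rangle/dt$ almost everywhere. If the coefficients are bounded and this difference stays away from zero, Theorem~\ref{thm:ent} bounds the occupation density in $L\log L$, however often the difference changes sign. We do not obtain an $L^p$-estimate in this generality.

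To prove these results, we compare $X$ with a diffusion on a space of jets in which the last coefficients are frozen. We freeze them at moving time averages rather than at their current values. A corrector of the kind used in \cite{PSV} then reduces the error to Littlewood--Paley coefficients of the path $t\mapsto\theta_t$ of last coefficients. These are square summable over scales for every bounded measurable path, and square summability turns out to be enough to bound the entropy.

Some of the ingredients are borrowed. Recovering entropy from Fisher information at all scales is classical, and the same principle underlies \cite{HZ,LMM}. The lift to a free nilpotent group follows Rothschild and Stein \cite{RS} and Kusuoka and Stroock \cite{KS}. The passage from entropy to $L^p$ uses F\"ollmer's drift \cite{Fo}.

Section~\ref{sec:2} sets up the notation, and Section~\ref{sec:3} studies the frozen diffusion. Section~\ref{sec:4} proves an entropy estimate at a fixed time. Section~\ref{sec:5} deduces the main results.

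\section{Notation and the Space of Jets}\label{sec:2}

We work on a filtered probability space that satisfies the usual conditions and carries an $m$-dimensional Brownian motion $W$. The filtration may be larger than that of $W$. The letter $N$ denotes constants depending only on dimensions, depths, and the bounds named $M$ or $M_k$ in the statement at hand. We write $v^{\otimes2}=vv^T$.

\begin{definition}
Let $\mathscr P^0$ be the class of real progressive processes whose paths are bounded on bounded intervals. For $n\ge1$, let $\mathscr P^n$ consist of the continuous adapted processes $Y$ with
\[
 dY=b\,dt+\sum_{j=1}^m\sigma_j\,dW^j,\qquad
 \sigma_j\in\mathscr P^{n-1},\quad b\in\mathscr P^{(n-2)\vee0}.
\]
We set $D_jY=\sigma_j$ and, when $n\ge2$, $D_0Y=b-\frac12\sum_jD_jD_jY$.
\end{definition}

The weight $\|\alpha\|$ of a word $\alpha=\alpha_1\cdots\alpha_k$ in the letters $0,\dots,m$ is $k$ plus the number of zeros. If $Y\in\mathscr P^n$ and $\|\alpha\|\le n$, then $D_\alpha Y=D_{\alpha_1}\cdots D_{\alpha_k}Y$ belongs to $\mathscr P^{n-\|\alpha\|}$. It is determined $dt\times d\PP$-almost everywhere. Let $\mathscr A$ be the set of nonempty words whose last letter is not $0$. Define $D_{[j]}=D_j$ and $D_{[k\alpha]}=[D_k,D_{[\alpha]}]$ for $\alpha\in\mathscr A$. We use the same notation for brackets of vector fields, and we regard $[\alpha]$ as a linear combination of words.

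\begin{definition}\label{def:type}
Let $0=n_0<n_1<\dots<n_\ell=n$, and split an $\R^d$-valued process into blocks $X=(X^{(1)},\dots,X^{(\ell)})$. We say that $X$ has \emph{type} $(n_1,\dots,n_\ell)$ if the components of $X^{(q)}$ belong to $\mathscr P^{n_q}$ and
\begin{equation}\label{eq:struct}
 D_{[\alpha]}X^{(q)}=0\qquad\text{for }\alpha\in\mathscr A,\ \|\alpha\|\le n_{q-1}.
\end{equation}
A word $\alpha\in\mathscr A$ \emph{belongs to block} $q$ if $n_{q-1}<\|\alpha\|\le n_q$. In that case, $J^\alpha_t\in\R^d$ is the vector whose $q$th block is $D_{[\alpha]}X^{(q)}_t$ and whose other blocks vanish.
\end{definition}

Condition \eqref{eq:struct} is empty when $\ell=1$. The process \eqref{eq:ex1} has type $(1,3)$, with $J^j=(D_jY',0)$ and $J^{0j}=(0,-D_jY'')$. The process \eqref{eq:ex2} has type $(2)$, with $J^{12}=(0,0,D_1H^2-D_2H^1)$.

Fix a type, and put $w_i=n_q$ when the coordinate $i$ lies in block $q$. Consider the arrays $z=(z^i_\alpha:1\le i\le d,\ \|\alpha\|\le w_i)$ that satisfy the linear relations obtained by differentiating \eqref{eq:struct}. These relations are $z^i_{\gamma[\alpha]}=0$ for $i$ in block $q$, $\alpha\in\mathscr A$, $\|\alpha\|\le n_{q-1}$ and $\|\gamma\alpha\|\le n_q$. Give the entry $z^i_\alpha$ the degree $w_i-\|\alpha\|$. The relations are homogeneous, so the space of arrays splits by degree as $E_0\oplus E$, where $E=E_1\oplus\dots\oplus E_n$. We set $E_s=\{0\}$ for $s>n$.

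Let $\pi z=(z^i_\emptyset)_i\in\R^d$. Let $\delta_\lambda$ act on $E_s$ as $\lambda^s$, and on the $i$th coordinate of $\R^d$ as $\lambda^{w_i}$. Define $(A_kz)^i_\alpha=z^i_{k\alpha}$ if $\|k\alpha\|\le w_i$, and $(A_kz)^i_\alpha=0$ otherwise. Then $A_k$ preserves the relations and maps $E_s$ into $E_{s+\|k\|}$.

If $X$ has the given type, write its jet as $(D_\alpha X^i_t)=c_t+Z_t$ with $c_t\in E_0$ and $Z_t\in E$. Let $\beta_t\in E_1$ be the It\^o drift of the entries of degree one. Then $X=\pi Z$ and
\begin{equation}\label{eq:jet}
 dZ=\sum_{j=1}^mA_j(Z+c)\,dW^j+\Bigl\{\Bigl(A_0+\frac12\sum_{j=1}^mA_j^2\Bigr)(Z+c)+\beta\Bigr\}dt.
\end{equation}
All of the roughness is contained in $c$ and $\beta$. We also have $J^\alpha_t=J^\alpha(Z_t+c_t)$, where $J^\alpha(\cdot)$ is the linear map that reads off the entries $z^i_{[\alpha]}$ in the block of $\alpha$.

The generator of \eqref{eq:jet} is quadratic in $c$, so we introduce a parameter in which it is affine. Let $\Theta$ be the set of pairs $\theta=(c,a)$, where $c\in E_0$ and $a$ is a symmetric matrix on $E_1$, such that
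\[
 \Sigma(\theta)=a-\sum_{j=1}^m(A_jc)^{\otimes2}\ge0.
\]
This set is closed and convex, and it has nonempty interior. Let $\partial_v$ be the derivative in the direction $v\in E$, let $\sA_k=\langle A_kz,\nabla\rangle$, and put
\begin{align*}
 \sB(c,a)&=\sum_{j=1}^m\sA_j\partial_{A_jc}+\frac12\operatorname{tr}(a\nabla^2)
   +\partial_{A_0c}+\frac12\sum_{j=1}^m\partial_{A_j^2c},\\
 L_\theta&=\sA_0+\frac12\sum_{j=1}^m\sA_j^2+\sB(\theta).
\end{align*}
The map $\sB$ is linear. At time $t$, the generator of \eqref{eq:jet} is $L_{\theta_t}+\partial_{\beta_t}$, where
\[
 \theta_t=\Bigl(c_t,\ \sum_j(A_jc_t)^{\otimes2}\Bigr).
\]

Averaging $\theta_t$ makes $\Sigma$ nonzero, and we represent $\Sigma$ by additional noise. Let $m'=m+\dim E_1+1$. Let $\varsigma_{m+1},\dots,\varsigma_{m'-1}$ be the columns of $\Sigma(\theta)^{1/2}$, and set $\varsigma_{m'}=0$. Define vector fields on $E$ by $V_k(z)=A_k(z+c)$ for $0\le k\le m$ and $V_l=\varsigma_l$ for $l>m$. Then
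\[
 L_\theta=V_0+\frac12\sum_{k=1}^{m'}V_k^2.
\]
Let $\mathscr A'$ be the analogue of $\mathscr A$ for the letters $0,\dots,m'$. If $\alpha\in\mathscr A$ and $\|\alpha\|\le n$, then $\pi V_{[\alpha]}(z)=J^\alpha(z+c)$. If $\alpha\in\mathscr A'\setminus\mathscr A$, then $V_{[\alpha]}$ is a constant vector in $E_{\|\alpha\|}$. In particular,
\begin{equation}\label{eq:new}
 V_{[\gamma l]}=\pm A_{\gamma_1}\cdots A_{\gamma_k}\varsigma_l,
 \qquad l>m,\quad\gamma\in\{0,\dots,m\}^k.
\end{equation}
In both cases, $\pi V_{[\alpha]}(z)$ lies for every $z\in E$ in the block $q$ with $n_{q-1}<\|\alpha\|\le n_q$. The matrix
\[
 \mathcal G(z,\theta)=\sum_{\alpha\in\mathscr A',\ \|\alpha\|\le n}\bigl(\pi V_{[\alpha]}(z)\bigr)^{\otimes2}
\]
is therefore block diagonal. It is continuous on $E\times\Theta$. We call $(z,\theta)$ \emph{$M$-good} if $|z|\le M$ and $\mathcal G(z,\theta)\ge I/M$.

\section{Initial Estimates for the Frozen Diffusion}\label{sec:3}

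Let $z_h$ be the diffusion with generator $L_\theta$ started at $z$. For $f\in C_b^\infty(\R^d)$, set $P^\theta_hf(z)=\EE f(\pi z_h)$. We write $\nabla_h^i=h^{w_i/2}\partial_i$, and we define $\nabla_h^\gamma$ for a multiindex $\gamma$ accordingly.

Let $G$ be the simply connected nilpotent group whose Lie algebra is generated by $e_0,\dots,e_{m'}$, subject only to the vanishing of brackets of weight greater than $n+1$. It carries dilations $\delta_\lambda$. We use exponential coordinates, and we identify the Lie algebra with the left-invariant vector fields. Brackets of the $V_k$ of weight greater than $n$ vanish. Hence $e_k\mapsto V_k$ integrates to a right action of $G$ on $E$, of the form
\[
 z\cdot g=\Lambda_1(g)z+\Lambda_0(g).
\]
Here $\Lambda_0$ and $\Lambda_1$ are polynomial in $g$, $\Lambda_1$ does not depend on the parameters, and $\Lambda_0$ is linear in $(c,\varsigma)$. By homogeneity,
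\begin{equation}\label{eq:scale}
 z\cdot\delta_\lambda g=\delta_\lambda\bigl(\Lambda_1(g)\delta_\lambda^{-1}z+\Lambda_0(g)\bigr).
\end{equation}

Let $g_t$ solve $dg=e_0(g)\,dt+\sum_{k\ge1}e_k(g)\circ dB^k$ from the identity, where $B$ is an $m'$-dimensional Brownian motion, and put $\mathbf g=g_1$. The elements $e_{[\alpha]}$, $\alpha\in\mathscr A'$, span the Lie algebra of a normal subgroup $G_0$ of codimension one. The variable $\mathbf g$ takes values in the hyperplane $G_1=\exp(e_0)G_0$. Brownian scaling gives
\[
 P^\theta_hf(z)=\EE f(\xi(\mathbf g)),\qquad \xi(g)=\pi(z\cdot\delta_{\sqrt h}\,g).
\]
The next lemma is our only use of the Malliavin calculus, and it concerns the fixed variable $\mathbf g$.

\begin{lemma}\label{lem:ibp}
Let $Q$ be a differential operator on $G_1$ with polynomial coefficients. Then
\[
 |\EE\,(QF)(\mathbf g)|\le N(Q)\,\bigl(\EE F(\mathbf g)^2\bigr)^{1/2}
\]
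for all smooth $F$ whose derivatives have polynomial growth. The constant is bounded when $Q$ ranges over a bounded subset of a finite-dimensional space.
\end{lemma}

\begin{proof}
The process $\exp(-te_0)g_t$ solves an autonomous equation on $G_0$. Its diffusion fields are $e_1,\dots,e_{m'}$, and its drift is $e_0$ minus the corresponding right-invariant field. Right-invariant fields commute with left-invariant ones, so the parabolic H\"ormander condition holds. The equation is polynomial and triangular. Hence its solution, the derivatives of its flow, and the inverse Jacobian have all moments.

Under these conditions, the inverse of the Malliavin matrix has all moments \cite[Theorems 4.5 and 4.8]{Ha}. Integration by parts \cite[Proposition 2.1.4]{Nu} then gives $\EE(QF)(\mathbf g)=\EE[F(\mathbf g)H_Q]$, where $H_Q\in L^2$ depends linearly on $Q$.
\end{proof}

Give $\partial_v$ the weight $r$ when $v\in E_r$, and give $\sA_{[\alpha]}$ the weight $\|\alpha\|$ when $\alpha\in\mathscr A$. Let $\mathscr O_s$ be the span of the products of these operators that have total weight $s$ and contain at least one factor $\partial_v$. This space is finite-dimensional, and we fix a norm on it. Since $[\sA_0,\partial_v]=-\partial_{A_0v}$ and $[\sA_0,\sA_{[\alpha]}]=\sA_{[0\alpha]}$, we have
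\begin{equation}\label{eq:orders}
 \sB(\theta')\in\mathscr O_2,\qquad [L_\theta,\sB(\theta')]\in\mathscr O_4
\end{equation}
for all pairs $\theta'$, whether or not they lie in $\Theta$. We call $\sT$ \emph{admissible} if it is one of
\[
 h^{s/2}O,\qquad \partial_\theta,\qquad h^{s/2}O\,\partial_\theta,
\]
where $s\le4$, $O$ is in the unit ball of $\mathscr O_s$, and $\partial_\theta$ is a derivative in a unit direction.

\begin{lemma}\label{lem:frozen}
Let $f\in C_b^\infty(\R^d)$ and $U(h,z,\theta)=P^\theta_hf(z)$. Then $U$ and its derivatives in $z$ are $C^1$ on $(0,\infty)\times E\times\Theta$, and $\partial_hU=L_\theta U$. Suppose that $|\theta|\le M$ and $h\le1$.
\begin{enumerate}
\item[(i)] For every $z$ and every admissible $\sT$,
\[
 |\sT U|\le N\sum_{1\le|\gamma|\le6}\bigl(P^\theta_h|\nabla_h^\gamma f|^2\bigr)^{1/2}.
\]
\item[(ii)] Suppose also that $(z,\theta)$ is $M$-good, and that $f=\Phi$ or $f=\nabla_h^i\Phi$ with $\Phi\in C_b^\infty(\R^d)$. If $\sT$ is admissible or the identity, then for every $k\ge1$,
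\[
 |\sT U|\le N(k)\Bigl\{\bigl(P^\theta_h\Phi^2\bigr)^{1/2}+h^k\|\Phi\|_{C^7}\Bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Smoothness in $(h,z)$ is clear from the formula for $\xi$, and $\partial_hU=L_\theta U$ is the backward equation. We claim that, for admissible $\sT$,
\begin{equation}\label{eq:rep}
 \sT U=\sum_{1\le|\gamma|\le6}\EE\,Q_\gamma\{(\nabla_h^\gamma f)\circ\xi\}(\mathbf g),
\end{equation}
where the $Q_\gamma$ do not depend on $z$ and lie in a bounded family as in Lemma~\ref{lem:ibp}.

Consider first $\partial_\theta$. We work in the interior of $\Theta$, where $U$ is smooth, and use the coordinates $(c,\Sigma)$. By \eqref{eq:scale}, a derivative of $f\circ\xi$ in $c$ or $\varsigma$ is a sum of polynomials in $g$ times $(\nabla_h^if)\circ\xi$. The law of $z_h$ depends on $\varsigma$ only through $\sum_l\varsigma_l^{\otimes2}$. We may therefore compute the derivative in $\Sigma$ in the direction $v^{\otimes2}$ by setting $\varsigma_{m'}=\lambda v$ and applying $\frac12\partial_\lambda^2$ at $\lambda=0$. Such directions span the symmetric matrices, so \eqref{eq:rep} holds for $\partial_\theta$, with $1\le|\gamma|\le2$. These formulas and their derivatives in $z$ extend continuously to $\Theta$. This proves the asserted regularity.

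Now let $\psi$ be smooth and $v\in E_r$. When the operators on the left act in $z$, we have
\begin{align*}
 h^{r/2}\partial_v(\psi\circ\xi)&=\sum_i\bigl(\pi\Lambda_1(g)v\bigr)^i\,(\nabla_h^i\psi)\circ\xi,\\
 h^{\|\alpha\|/2}V_{[\alpha]}(\psi\circ\xi)&=\frac{d}{ds}\Big|_{s=0}(\psi\circ\xi)\bigl(\exp(se_{[\alpha]})g\bigr).
\end{align*}
The second right-hand side is given by a polynomial vector field tangent to $G_1$. Moreover, $\sA_{[\alpha]}=V_{[\alpha]}-\partial_v$ with $v=V_{[\alpha]}(0)\in E_{\|\alpha\|}$. Operators in $z$ commute with operators in $g$, so \eqref{eq:rep} follows by applying the factors of $O$ one at a time. The required factor $\partial_v$ ensures that $|\gamma|\ge1$. Lemma~\ref{lem:ibp} now gives (i).

For (ii), we differentiate along left-invariant fields:
\[
 e_{[\alpha]}(\psi\circ\xi)=h^{\|\alpha\|/2}\bigl\langle\pi V_{[\alpha]}(z\cdot\delta_{\sqrt h}\,g),\ (\nabla\psi)\circ\xi\bigr\rangle.
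\]
Since $(z,\theta)$ is $M$-good, the $i$th basis vector of $\R^d$ equals $\sum_\alpha R^i_\alpha\,\pi V_{[\alpha]}(z)$ with $|R^i_\alpha|\le N$. The sum runs over words belonging to the block of $i$, so $\|\alpha\|\le w_i$. The difference $\pi V_{[\alpha]}(z\cdot\delta_{\sqrt h}\,g)-\pi V_{[\alpha]}(z)$ lies in the same block, and it is $\sqrt h$ times a polynomial in $g$ with bounded degree and coefficients. Consequently,
\[
 (\nabla_h^i\psi)\circ\xi=\sum_\alpha R^i_\alpha h^{(w_i-\|\alpha\|)/2}e_{[\alpha]}(\psi\circ\xi)
   +\sqrt h\sum_{i'}p_{ii'}(g)\,(\nabla_h^{i'}\psi)\circ\xi,
\]
where the $p_{ii'}$ are polynomials of the same kind.

Substitute this identity repeatedly into \eqref{eq:rep}, or into the formula for $U$. Each substitution either removes a derivative from $\Phi$ or gains a factor $\sqrt h$. After at most $2k+7$ steps, every term has either no derivative on $\Phi$ or a factor $h^k$. Lemma~\ref{lem:ibp} completes the proof.
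\end{proof}

\section{An Entropy Estimate}\label{sec:4}

In this section, $Z$ is any solution of \eqref{eq:jet} with progressive $c$ and $\beta$ such that $|\theta_t|\le M$. We put $X=\pi Z$, and we set $\theta_t=0$ for $t<0$.

Fix a terminal time $\tau>0$. For $u<\tau$ we always write $h=\tau-u$. Given a function $\varphi$ on $[0,1]$, set
\[
 \theta[\varphi]_u=\int_0^1\theta_{u-hs}\,\varphi(s)\,ds.
\]
Choose a smooth probability density $\kappa$ with support in $(0,1)$. Choose also a smooth function $\kappa_0$ on $[0,1]$ that vanishes near $1$ and satisfies $\kappa_0(0)=1$ and $\int\kappa_0=0$. Define
\[
 \bt_u=\theta[\kappa]_u\in\Theta,\qquad r_u=h\,\theta[\kappa_0]_u.
\]
These processes are adapted and locally Lipschitz on $(-\infty,\tau)$. We denote their derivatives in $u$ by a prime. For fixed $t$, the derivative of $s=(u-t)/h$ is $(1+s)/h$. It follows that
\begin{equation}\label{eq:decomp}
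 h\bt'=\theta\bigl[((1+s)\kappa)'\bigr],\qquad
 \theta-\bt=r'+\eta,\qquad
 \eta=-\theta\bigl[\kappa+(1+s)\kappa_0'\bigr].
\end{equation}
Both kernels in \eqref{eq:decomp} have integral zero, as does $\kappa_0$. Put
\[
 \Delta_u=|r_u|/h+h|\bt'_u|+|\eta_u|\le N,\qquad
 S(\tau)=\int_{\tau-1}^\tau\Delta_u^2\,\frac{du}{h}.
\]
Finally, let $F(x)=(1+x)\log(1+x)$. The aim of this section is the following estimate.

\begin{theorem}\label{thm:fixed}
Let $0<h_0\le\tau\wedge1$, let $\zeta$ be a stopping time, and let $\Xi\ge1$ be a random variable with $\EE\,\Xi^k\le M_k<\infty$ for all $k$. Suppose that $(Z_u,\bt_u)$ is $M$-good whenever $u<\zeta$ and $0<h\le h_0\wedge\Xi^{-1}$. Suppose also that
\[
 \mathcal E=\EE\Bigl[S(\tau)+\int_0^\tau|\beta_u|^2du\Bigr]<\infty.
\]
Then the measure $\PP(X_\tau\in\cdot\,,\ \zeta\ge\tau)$ has a density $p$, and
\[
 \int_{\R^d}F(p)\,dx\le N\bigl(1+\log(1/h_0)+\mathcal E\bigr).
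\]
\end{theorem}

We first show that the condition on $S$ costs nothing after integration in time.

\begin{lemma}\label{lem:square}
There is a constant $N_0$ such that $\int_0^M\exp(S(\tau)/N_0)\,d\tau\le N_0$ for every path. In particular, $\EE S(\tau)<\infty$ for almost every $\tau>0$.
\end{lemma}

\begin{proof}
Up to a constant factor, $S$ is bounded by a sum of three functions of the form
\[
 S_\varphi(\tau)=\int_0^1|\theta*\varphi_h(\tau)|^2\,\frac{dh}h,\qquad\varphi_h=h^{-1}\varphi(\cdot/h),
\]
where $\varphi$ has bounded variation, support in $[1,2]$, and integral zero. Thus $|\widehat\varphi(x)|\le N(|x|\wedge|x|^{-1})$.

Let $\mathcal J$ be an interval. On $\mathcal J$, the part of $S_\varphi$ with $h\le|\mathcal J|$ depends only on the restriction of $\theta$ to an interval of length $3|\mathcal J|$. By Plancherel's theorem, its average over $\mathcal J$ is at most $N$. For $h>|\mathcal J|$, the function $\theta*\varphi_h$ is bounded by $N$ and oscillates on $\mathcal J$ by at most $N|\mathcal J|/h$. The remaining part of $S_\varphi$ therefore has oscillation at most $N$.

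Hence $S_\varphi$ has BMO norm at most $N$, and its averages over unit intervals are at most $N$. The John--Nirenberg inequality gives the first claim. The second follows by Fubini's theorem, since $M$ may be increased at will.
\end{proof}

We next construct a mollifier with bounded logarithmic derivatives. Let $\mathsf k$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|x|^2})$, and let $\mathsf k_\eps$ be its image under $\delta_{\sqrt\eps}$. Define
\[
 K_\eps=\mathsf k_\eps*\mathsf k_{\eps/2}*\mathsf k_{\eps/4}*\cdots.
\]
This is the density of an almost surely convergent sum of independent variables. It is even, and
\begin{equation}\label{eq:K}
 K_{2\eps}=\mathsf k_{2\eps}*K_\eps,\qquad |\nabla_\eps^\gamma K_\eps|\le N(\gamma)K_\eps.
\end{equation}
For a subprobability measure $\nu$, put $\rho=\nu*K_\eps$ and $\mathcal I_\eps(\nu)=\int|\nabla_\eps\rho|^2/\rho\,dx$, with $\mathcal I_\eps(0)=0$. By \eqref{eq:K}, $\mathcal I_\eps(\nu)\le N$.

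\begin{lemma}\label{lem:debruijn}
We have $\int F(\nu*K_\eps)\,dx\le\int F(\nu*K_{2\eps})\,dx+N\mathcal I_\eps(\nu)$.
\end{lemma}

\begin{proof}
By convexity of $F$ and symmetry of $\mathsf k$, the difference of the two integrals is at most
\[
 \int F'(\rho)(\rho-\mathsf k_{2\eps}*\rho)\,dx
 =\frac12\iint\mathsf k_{2\eps}(y)\{F'(a)-F'(b)\}(a-b)\,dx\,dy,
\]
where $a=\rho(x+y)$ and $b=\rho(x)$. We have the elementary inequalities
\[
 \{F'(a)-F'(b)\}(a-b)\le(a-b)\log(a/b)\le\bigl(4+|\log(a/b)|\bigr)(\sqrt a-\sqrt b)^2.
\]
Write $y=\delta_{\sqrt\eps}\,\tilde y$. Then $|\log(a/b)|\le N|\tilde y|$ by \eqref{eq:K}, while $\int(\sqrt a-\sqrt b)^2dx\le|\tilde y|^2\mathcal I_\eps(\nu)/4$. It remains to integrate in $y$.
\end{proof}

The next lemma is the main step. It bounds the Fisher information at scale $\eps$ quadratically in the oscillation of $\theta$ at nearby scales.

\begin{lemma}\label{lem:fisher}
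Assume the hypotheses of Theorem~\ref{thm:fixed}, and let $0<\eps\le h_0^2$. Set
\[
 \nu_\eps=\PP(X_\tau\in\cdot\,,\ \zeta>\tau-\eps),\qquad
 \mathfrak d(h)^2=\EE\bigl[\Delta_u^2+h|\beta_u|^2\bigr].
\]
Let $\omega(h)=(h/\eps\wedge\eps/h)^{1/2}$ for $h>0$, and let $\omega(h)=0$ for $h\le0$. Then $\mathcal I_\eps(\nu_\eps)\le N\mathcal B_\eps$, where
\[
 \mathcal B_\eps=\eps^{1/4}+\EE\,\omega(\tau-\zeta)+\int_0^{h_0}\omega(h)^{1/2}\,\mathfrak d(h)^2\,\frac{dh}h.
\]
\end{lemma}

\begin{proof}
We may assume that $\nu_\eps\ne0$. Write $\mathcal I=\mathcal I_\eps(\nu_\eps)$ and $\mathbf s=\nabla_\eps\log(\nu_\eps*K_\eps)$, so that $|\mathbf s|\le N$. We use two test functions $\phi$ and $\psi$, defined by
\[
 \Phi_i=K_\eps*\mathbf s_i,\qquad \phi=-\sum_i\nabla_\eps^i\Phi_i,\qquad \psi=K_\eps*|\mathbf s|^2\le N.
\]
Since $K_\eps$ is even, $\nu_\eps(\phi)=\nu_\eps(\psi)=\mathcal I$. By \eqref{eq:K} and Jensen's inequality,
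\begin{equation}\label{eq:dom}
 |\nabla_\eps^\gamma\Phi_i|+|\nabla_\eps^\gamma\psi|\le N\sqrt\psi,\qquad 0\le|\gamma|\le7.
\end{equation}
In the rest of the proof, $0<h\le\sqrt\eps$.

\emph{Step 1: the corrected process.} Let $f$ be $\phi$ or $\psi$, let $U=P^\theta_hf$, and put
\[
 Y_u=\bigl(U-\sB(r_u)U\bigr)(h,Z_u,\bt_u).
\]
We apply It\^o's formula, using $\partial_hU=L_{\bt}U$ and $L_\theta-L_{\bt}=\sB(r'+\eta)$. The terms containing $r'$ and no factor $r$ cancel, and the drift of $Y$ is
\begin{align*}
 b_u={}&\bigl\{\sB(\eta)+\partial_\beta+\bt'\cdot\partial_\theta\bigr\}U-[L_{\bt},\sB(r)]U\\
 &-\bigl\{\sB(\theta-\bt)+\partial_\beta+\bt'\cdot\partial_\theta\bigr\}\sB(r)U.
\end{align*}
Let $U^*_u$ be the supremum of $|\sT U|(h,Z_u,\bt_u)$ over admissible $\sT$. By \eqref{eq:orders} and the bound $|r|\le Nh$,
\begin{equation}\label{eq:drift}
 |b_u|\le\frac Nh\bigl(\Delta_u+\sqrt h\,|\beta_u|\bigr)U_u^*,\qquad |\sB(r_u)U|\le N\Delta_uU_u^*.
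\end{equation}

Lemma~\ref{lem:frozen}(i) gives $U^*_u\le N(\eps)\sqrt h$. Thus $Y$ is bounded, $Y_u\to f(X_\tau)$ as $u\uparrow\tau$, and $\EE\int|b_u|\,du<\infty$. Let $\chi_u$ be the indicator of $\{\zeta>u\wedge(\tau-\eps)\}$. Stopping at $\zeta$ if $\zeta\le\tau-\eps$, and at $\tau$ otherwise, we obtain
\begin{equation}\label{eq:identity}
 \mathcal I+\EE[Y_\zeta;\ u<\zeta\le\tau-\eps]=\EE[\chi_uY_u]+\EE\int_u^\tau\chi_tb_t\,dt.
\end{equation}

\emph{Step 2: pointwise bounds.} Set
\[
 \Psi_u=P_h^{\bt_u}\psi(Z_u),\qquad \omega_0(h)=1\wedge\sqrt{h/\eps},\qquad
 R=\eps+\eps^{-4n-1}\mathbf 1_{\{\Xi>\eps^{-1/2}\}}.
\]
The moment bounds on $\Xi$ give $\EE R^2\le N\eps^2$. We claim that, on $\{\chi_u=1\}$,
\begin{equation}\label{eq:point}
\begin{aligned}
 U_u^*&\le N\omega_0(h)\bigl(\sqrt{\Psi_u}+R\bigr)&&\text{if }f=\psi,\\
 U_u^*+\mathbf 1_{\{h\ge\eps\}}|U|&\le N\omega(h)\bigl(\sqrt{\Psi_u}+R\bigr)&&\text{if }f=\phi.
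\end{aligned}
\end{equation}
For $h<\eps$, this follows from Lemma~\ref{lem:frozen}(i) and \eqref{eq:dom}.

Suppose that $h\ge\eps$. Then $\omega(h)\ge\eps^{1/4}$, and the $C^7$-norms of $\psi$ and $\Phi_i$ are at most $N\eps^{-4n}$. If $\Xi>\eps^{-1/2}$, these facts and Lemma~\ref{lem:frozen}(i) give the claim. Otherwise $(Z_u,\bt_u)$ is $M$-good. We then apply Lemma~\ref{lem:frozen}(ii), with $k=8n+4$, to $\psi$ and to the terms of
\[
 \phi=-\sum_i(\eps/h)^{w_i/2}\,\nabla_h^i\Phi_i.
\]
Together with \eqref{eq:dom}, this proves \eqref{eq:point}. By continuity, \eqref{eq:point} also holds at the time $\zeta$ appearing in \eqref{eq:identity}.

Put $y(h)=\eps+\EE[\chi_u\Psi_u]\le N$. By \eqref{eq:drift} and the Cauchy--Schwarz inequality, $\EE|\chi_ub_u|$ is at most $N\omega_0\mathfrak d\sqrt y/h$ when $f=\psi$, and at most $N\omega\mathfrak d\sqrt y/h$ when $f=\phi$.

\emph{Step 3: the function $\psi$.} Let $\mathfrak m(h)=\PP(\eps\le\tau-\zeta<h)$, and define the finite nondecreasing function
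\[
 \bar y(h)=\mathcal I+\eps+\mathfrak m(h)+\int_0^h\omega_0\,\mathfrak d\sqrt y\ \frac{ds}s.
\]
Taking $f=\psi$ in \eqref{eq:identity} gives $y\le N\bar y+N\mathfrak d\sqrt y$. Hence $y\le N(\bar y+\mathfrak d^2)$. Substituting this into the definition of $\bar y$, we find that
\[
 \bar y(h)\le\mathcal I+\eps+\mathfrak m(h)+N\int_0^h\omega_0\mathfrak d^2\,\frac{ds}s+N\sqrt{\bar y(h)}\int_0^h\omega_0\mathfrak d\,\frac{ds}s.
\]
Since $\int_0^h\omega_0\,ds/s\le2+\log^+(h/\eps)$, it follows that
\[
 y(h)\le N\Bigl\{\mathcal I+\eps+\mathfrak m(h)+\mathfrak d(h)^2+\bigl(1+\log^+(h/\eps)\bigr)\int_0^h\omega_0\mathfrak d^2\,\frac{ds}s\Bigr\}.
\]
We integrate this against $\omega(h)\,dh/h$, a measure of total mass $4$. Direct calculation gives
\begin{gather*}
 \int_0^\infty\omega\,\mathfrak m\,\frac{dh}h\le2\,\EE\,\omega(\tau-\zeta),\\
 \omega_0(s)\int_s^\infty\omega(h)\bigl(1+\log^+(h/\eps)\bigr)\frac{dh}h\le N\omega(s)^{1/2}.
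\end{gather*}
Therefore
\begin{equation}\label{eq:y}
 \int_0^{\sqrt\eps}\omega\,y\,\frac{dh}h\le N(\mathcal I+\mathcal B_\eps).
\end{equation}

\emph{Step 4: the function $\phi$.} Take $f=\phi$ and $h=\sqrt\eps$ in \eqref{eq:identity}. By \eqref{eq:point}, the two terms involving $Y$ are together at most $N\eps^{1/4}+N\EE\,\omega(\tau-\zeta)$. The Cauchy--Schwarz inequality and \eqref{eq:y} now give
\[
 \mathcal I\le N\mathcal B_\eps+N\int_0^{\sqrt\eps}\omega\,\mathfrak d\sqrt y\,\frac{dh}h
 \le N\mathcal B_\eps+N\sqrt{\mathcal B_\eps(\mathcal I+\mathcal B_\eps)}.
\]
As $\mathcal I$ is finite, we conclude that $\mathcal I\le N\mathcal B_\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\eps$ run through the values $2^{-k}h_0^2$, $k\ge0$. For each $h$, the sum of $\omega(h)^{1/2}$ over these values is at most $N$. Hence $\sum_\eps\mathcal B_\eps\le N(1+\mathcal E)$. Since $\nu_\eps\le\nu_{2\eps}$ and $F$ is increasing, the last two lemmas give
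\[
 \int F(\nu_\eps*K_\eps)\,dx\le\int F(\nu_{2\eps}*K_{2\eps})\,dx+N\mathcal B_\eps.
\]
For $\eps=h_0^2$, the left-hand side is at most $1+\log(1+\sup K_\eps)\le N(1+\log(1/h_0))$.

The measure $\nu=\PP(X_\tau\in\cdot\,,\ \zeta\ge\tau)$ is dominated by every $\nu_\eps$. Summing, we see that $\int F(\nu*K_\eps)\,dx$ satisfies the asserted bound for each of our values of $\eps$. The functions $\nu*K_\eps$ are therefore uniformly integrable, and they converge weakly to $\nu$. Thus $\nu$ has a density, and the bound passes to the limit by convexity of $F$.
\end{proof}

\section{Densities and Occupation Estimates}\label{sec:5}

We begin with H\"ormander's theorem for general It\^o processes.

\begin{theorem}\label{thm:main}
Let $X$ have type $(n_1,\dots,n_\ell)$. Let $\mathcal H_t$ be the event that the vectors $J^\alpha_t$, with $\alpha\in\mathscr A$ and $\|\alpha\|\le n_\ell$, span $\R^d$. Then, for almost every $t>0$, the measure $\PP(\{X_t\in\cdot\,\}\cap\mathcal H_t)$ is absolutely continuous.
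\end{theorem}

\begin{proof}
Replace $c$ and $\beta$ by zero whenever $|c|+|\beta|>k$, and solve \eqref{eq:jet} with the same initial value. On the event that $|c|+|\beta|\le k$ throughout $[0,t]$, nothing changes up to time $t$. These events exhaust the probability space as $k\to\infty$. We may therefore assume that $c$ and $\beta$ are bounded.

By Lemma~\ref{lem:square} and Fubini's theorem, almost every $\tau$ has two properties: $\EE S(\tau)<\infty$, and $\tau$ is almost surely a Lebesgue point of $\theta$. Fix such a $\tau$. Then $(Z_u,\bt_u)\to(Z_\tau,\theta_\tau)$ almost surely as $u\uparrow\tau$. On $\mathcal H_\tau$, the matrix $\mathcal G(Z_\tau,\theta_\tau)$ is positive definite.

For a large integer $M$, let $\zeta_M$ be the infimum of the times $u\in[\tau-1/M,\tau)$ at which $(Z_u,\bt_u)$ is not $M$-good. Set $\zeta_M=\tau$ if there are none. By continuity of $\mathcal G$, the event $\mathcal H_\tau$ is almost surely contained in $\bigcup_M\{\zeta_M=\tau\}$. Theorem~\ref{thm:fixed}, with $h_0=1/M$ and $\Xi=1$, shows that each measure $\PP(X_\tau\in\cdot\,,\ \zeta_M=\tau)$ is absolutely continuous.
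\end{proof}

For a uniform estimate, we must consider coefficients that oscillate rapidly. An oscillating diffusion coefficient averages to new noise, but an oscillating drift may average to zero. We therefore call a word $\alpha\in\mathscr A$ belonging to block $q$ \emph{regular} for $X$ in either of two cases:
\begin{itemize}
\item $\|\alpha\|<n_q$;
\item $\|\alpha\|=n_q$, and the terms in the expansion of $D_{[\alpha]}X^{(q)}$ that begin with $D_0$ sum to zero.
\end{itemize}
In particular, every word without the letter $0$ is regular.

\begin{theorem}\label{thm:ent}
Let $X$ have type $(n_1,\dots,n_\ell)$, and let $T\le M$ be a stopping time. Suppose that, for $t<T$,
\begin{equation}\label{eq:unif}
 |Z_t|+|c_t|+|\beta_t|\le M,\qquad \sum_{\alpha\text{ regular}}(J_t^\alpha)^{\otimes2}\ge I/M.
\end{equation}
Then the occupation measure $\mu(\Gamma)=\EE\int_0^T\mathbf 1_\Gamma(t,X_t)\,dt$ has a density $p$ on $\R_+\times\R^d$, and
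\[
 \iint p\log(1+p)\,dx\,dt\le N,\qquad \mu(\Gamma)\le\frac N{\log(2+1/|\Gamma|)}.
\]
\end{theorem}

\begin{proof}
Set $c$ and $\beta$ equal to zero from time $T$ on, and continue $Z$ by \eqref{eq:jet}. Fix $\tau\in(0,M)$ and put $h_0=1\wedge\tau/2$. Let $u<T$ with $0<h\le h_0$. Write $\operatorname{Av}$ for the average over $t\in[u-h,u]$ that defines $\bt_u$, and let $\bar c=\operatorname{Av}c_t$. Then
\begin{equation}\label{eq:var}
 \Sigma(\bt_u)=\sum_{j=1}^m\operatorname{Av}\bigl(A_j(c_t-\bar c)\bigr)^{\otimes2}.
\end{equation}

For a regular word $\alpha$, decompose
\[
 J^\alpha_t=J^\alpha(Z_u+\bar c)+J^\alpha(c_t-\bar c)+J^\alpha(Z_t-Z_u).
\]
Let $x\in\R^d$ be a unit vector, and write $\mathcal G=\mathcal G(Z_u,\bt_u)$. The first term is $\pi V_{[\alpha]}(Z_u)$, so its inner product with $x$ has square at most $\langle\mathcal Gx,x\rangle$. By regularity, the second term is a fixed linear combination of vectors
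\[
 \pi A_{\gamma_1}\cdots A_{\gamma_k}A_j(c_t-\bar c),\qquad 1\le j\le m,\quad\|\gamma\|=\|\alpha\|-1.
\]
By \eqref{eq:var} and \eqref{eq:new}, the mean square of the inner product of such a vector with $x$ is at most
\[
 \sum_{l>m}\langle x,\pi V_{[\gamma l]}\rangle^2\le\langle\mathcal Gx,x\rangle.
\]
Averaging \eqref{eq:unif} therefore yields
\begin{equation}\label{eq:good}
 1/M\le N\langle\mathcal Gx,x\rangle+N\sum_\alpha\operatorname{Av}|J^\alpha(Z_t-Z_u)|^2.
\end{equation}

Let $\Xi_0$ be the $\frac14$-H\"older seminorm of $Z$ on $[0,T]$. By Kolmogorov's criterion, each of its moments is bounded in terms of $M$. The last term in \eqref{eq:good} is at most $N\Xi_0^2\sqrt h$. Hence $(Z_u,\bt_u)$ is $N$-good when $h\le1/\Xi$, where $\Xi=N(1+\Xi_0^4)$ for a suitable $N$.

Apply Theorem~\ref{thm:fixed} with $\zeta=T$, and integrate in $\tau$ using Lemma~\ref{lem:square}. This gives the first bound. The second follows by splitting $\Gamma$ according to whether $p>|\Gamma|^{-1/2}$, and using $\mu(\Gamma)\le M$ when $|\Gamma|\ge1$.
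\end{proof}

\begin{remark}
The exceptional times in Theorem~\ref{thm:main} cannot be removed, even when $d=n=1$; see \cite{FK}. Nor can the restriction to regular words be dropped from Theorem~\ref{thm:ent}. Let $m=1$, and let $H$ be a deterministic sawtooth function with slopes $\pm1$ and amplitude $\eps$. The process $X=(W,\int H\,dW)$ has type $(3)$, with $J^1=(1,H)$ and $J^{01}=(0,\pm1)$. These vectors span uniformly, but the second component of $X$ tends to zero with $\eps$.
\end{remark}

We now specialize to iterated time integrals. In this case, conditioning on an event changes only the term $\beta$ in \eqref{eq:jet}, and the entropy estimate improves to Krylov's estimate.

\begin{theorem}\label{thm:Lp}
Let $0\le k_1<\dots<k_\ell$ be integers. Suppose that each block $X^{(q)}$ has $k_q$ continuous time derivatives, and that the last of them is an It\^o process
\[
 dY^{(q)}=b^{(q)}dt+\sigma^{(q)}dW
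\]
with locally bounded progressive coefficients. Let $T\le M$ be a stopping time. Suppose that, for $t<T$, the process $X^{(q)}$, its first $k_q$ derivatives, $b^{(q)}$ and $\sigma^{(q)}$ are bounded by $M$, and that $\sigma^{(q)}(\sigma^{(q)})^T\ge I/M$. Then there are finite constants $p$ and $N$, depending only on $M$, the $k_q$ and the dimensions, such that
\[
 \EE\int_0^T|f(t,X_t)|\,dt\le N\|f\|_{L^p(\R_+\times\R^d)}
\]
for every Borel function $f$.
\end{theorem}

\begin{proof}
Set $n_q=2k_q+1$. Then $D_\gamma X^{(q)}=0$ for every word $\gamma$ that contains a nonzero letter and has $\|\gamma\|<n_q$. It follows that $X$ has type $(n_1,\dots,n_\ell)$, that all words are regular, and that
\[
 J^\alpha(Z_t)=0,\qquad A_jZ_t=0\quad(1\le j\le m).
\]
For the word $\alpha$ consisting of $k_q$ zeros followed by $j$, we have $D_{[\alpha]}X^{(q)}=\pm\sigma_j^{(q)}$. Thus \eqref{eq:unif} holds with a larger $M$. Stop $c$ and $\beta$ at $T$ as before. The last term in \eqref{eq:good} vanishes, so we may take $\Xi=1$, $\zeta=T$ and $h_0=1\wedge\tau/2$.

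Let $\Gamma$ be a Borel set with time sections $\Gamma_\tau$. Put
\[
 \Omega_\tau=\{T\ge\tau,\ X_\tau\in\Gamma_\tau\},\qquad \mathfrak p(\tau)=\PP(\Omega_\tau),\qquad
 \mathcal M(\tau)=\EE\,e^{S(\tau)/N_0}.
\]
By Lemma~\ref{lem:square}, $\int_0^M\mathcal M\,d\tau\le N$. Fix $\tau$ with $\mathfrak p(\tau)>0$ and $\mathcal M(\tau)<\infty$, and let $\mathbb Q=\PP(\,\cdot\mid\Omega_\tau)$.

By Girsanov's theorem for absolutely continuous measures, $W-\int\vartheta\,dt$ is a $\mathbb Q$-Brownian motion for some predictable $\vartheta$. For bounded predictable $v$, the variable $\exp(\int_0^\tau v\,dW-\frac12\int_0^\tau|v|^2dt)$ has $\mathbb Q$-expectation at most $1/\mathfrak p$. Take $v=\vartheta\mathbf 1_{\{|\vartheta|\le k\}}$, apply Jensen's inequality, and let $k\to\infty$. This proves the first of the bounds
\[
 \EE^{\mathbb Q}\int_0^\tau|\vartheta|^2dt\le2\log(1/\mathfrak p),\qquad
 \EE^{\mathbb Q}S(\tau)\le N_0\log(\mathcal M/\mathfrak p).
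\]
The second is also Jensen's inequality.

Under $\mathbb Q$ we have $T\ge\tau$, so $A_jZ=0$ on $[0,\tau]$. On this interval, $Z$ therefore solves \eqref{eq:jet} with the new Brownian motion and with $\beta$ replaced by $\beta+\sum_j\vartheta^jA_jc\in E_1$. We apply Theorem~\ref{thm:fixed} under $\mathbb Q$. A probability density $\rho$ carried by $\Gamma_\tau$ satisfies $\int F(\rho)\ge\int\rho\log\rho\ge\log(1/|\Gamma_\tau|)$. Hence, for some $N_1\ge1$,
\[
 \log\frac1{|\Gamma_\tau|}\le N_1\log\frac{e\mathcal M}{h_0\,\mathfrak p}\le N_1\log\frac{e\mathcal M}{h_0\,\mathfrak p^6}.
\]

Set $p_0=6N_1$. We have shown that $\mathfrak p\le(e\mathcal M/h_0)^{1/6}|\Gamma_\tau|^{1/p_0}$ for almost every $\tau$. By H\"older's inequality, $(\mathcal M/h_0)^{1/3}$ has integral at most $N$ over $(0,M)$. Consequently,
\[
 \mu(\Gamma)=\int_0^M\mathfrak p(\tau)\,d\tau\le N\Bigl(\int_0^M|\Gamma_\tau|^{2/p_0}d\tau\Bigr)^{1/2}\le N|\Gamma|^{1/p_0}.
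\]
Since $\mu$ has mass at most $M$, integration over the level sets of $|f|$ proves the theorem for any $p>p_0$.
\end{proof}

\begin{remark}
Consider the chain
\[
 dX^{(1)}=b_t\,dt+\sigma_t\,dW,\qquad
 dX^{(q)}=f_q\bigl(t,X^{(q-1)},\dots,X^{(\ell)}\bigr)dt,\quad 2\le q\le\ell.
\]
Assume that $b$ and $\sigma$ are bounded and progressive, that $\sigma\sigma^T$ is uniformly positive definite, and that each $f_q$ is smooth with a surjective Jacobian $B_q$ in the variables $x^{(q-1)}$. Then Theorem~\ref{thm:Lp} applies up to the exit time from any bounded subset of $\R_+\times\R^d$, with $k_q=q-1$ and $\sigma^{(q)}=B_q\cdots B_2\sigma$. This gives, in local form, the estimate sought in \cite[Remark~5.5]{Br} and, for smooth drifts, in \cite{Me}. The kinetic equation of \cite{HZ,LMM} corresponds to $\ell=2$ and $f_2=x^{(1)}$.
\end{remark}

We close with an existence theorem in which the drift is measurable and is not confined to the directions of the noise.

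\begin{corollary}
Let $\sigma_1,\dots,\sigma_m\in C_b^2(\R^d;\R^d)$, and suppose that the vectors $\sigma_j$ and $[\sigma_i,\sigma_j]$ span $\R^d$ at every point. Then, for every bounded Borel function $b:\R_+\times\R^d\to\R^d$ and every initial point, the equation
\[
 dX_t=b(t,X_t)\,dt+\sum_j\sigma_j(X_t)\,dW^j_t
\]
has a weak solution. Every weak solution has a density at almost every time.
\end{corollary}

\begin{proof}
Every solution has type $(2)$, with $J^j=\sigma_j(X)$ and $J^{ij}=[\sigma_i,\sigma_j](X)$. The last assertion thus follows from Theorem~\ref{thm:main}.

For existence, let $b_k$ be mollifications of $b$, so that $b_k\to b$ boundedly and almost everywhere. The laws of the corresponding solutions are tight, and we pass to a convergent subsequence. Fix a finite time interval, and let $\mu_k$ and $\mu$ be the occupation measures of the approximations and of the limit.

The words $j$ and $ij$ are regular. Hence Theorem~\ref{thm:ent} applies uniformly in $k$ up to the exit time from any ball. Together with tightness, this shows that the densities of the $\mu_k$ are uniformly integrable. They therefore converge weakly in $L^1$ to a density of $\mu$. By Egorov's theorem,
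\[
 \int|b_k-g|\,d\mu_k\longrightarrow\int|b-g|\,d\mu
\]
for each bounded continuous $g$. The right-hand side can be made arbitrarily small by the choice of $g$. We may thus replace $b_k$ by $g$ in the martingale problem, pass to the limit, and replace $g$ by $b$, with arbitrarily small total error. The limit law solves the martingale problem for $b$.
\end{proof}

\end{document}
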